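\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bu}{\bar u}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{Diam}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
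\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Err}{Err}

\begin{document}

\title{Codimension one collapsing of Einstein four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that closed Einstein four-manifolds with $\Ric=-3g$ and bounded diameter cannot collapse to a three-dimensional space, and that every compact three-dimensional limit of closed oriented Ricci-flat four-manifolds is a non-collapsed $\RCD(0,3)$ space. Nothing is assumed about the Euler characteristic or the curvature tensor, so bubbles may accumulate everywhere in the limit. The main tool is a monotonicity formula for collapsed Einstein four-manifolds, which couples the three-dimensional heat kernel entropy to the injectivity radius.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and main results}

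Let $(M_j,g_j)$ be closed Einstein four-manifolds of bounded diameter, with $\Ric=\lambda_jg_j$ and $|\lambda_j|\le3$. With the volume measures normalized to have mass one, a subsequence converges in the measured Gromov--Hausdorff sense,
\begin{equation}\label{e:limit}
(M_j,g_j,\m_j)\longrightarrow(X,d,\m),\qquad \lambda_j\longrightarrow\lambda .
\end{equation}
There is an integer $k$, the \emph{dimension} of $X$, such that the tangent cone at $\m$-almost every point is $\R^k$ \cite{CC,CoN}. The case $k=4$ is well understood. By Cheeger--Naber \cite{CN}, the $M_j$ then have finitely many diffeomorphism types and $X$ is an Einstein orbifold.

Collapsing occurs already on the K3 surface. Ricci-flat metrics with $k=2$ were described by Gross--Wilson \cite{GW} and, for arbitrary singular fibers, by Chen--Viaclovsky--Zhang \cite{CVZ}. Examples with $k=3$ and $k=1$ are in \cite{Fos,HSVZ}, and Sun--Zhang \cite{SZ} classified the limits. The general theory behind these examples is that of Cheeger--Tian \cite{CT}, developed further by Naber--Tian \cite{NT} and Lott \cite{Lott}. It assumes that the Euler characteristics, or equivalently the $L^2$-norms of the curvature, are bounded. The collapse then has bounded curvature away from finitely many points.

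For $k<4$ this assumption is a real restriction. Ozuch \cite{Oz} has constructed positive Einstein four-manifolds with arbitrarily large second Betti number. Without the assumption, curvature may blow up near every point of $X$, and there may be no open set on which to pass to the limit in the Einstein equation.

A basic test is Bochner's theorem. Collapse along circles produces approximate Killing fields. One therefore expects that the circles must have constant length when $\lambda=0$, and that they cannot exist when $\lambda<0$. Rong \cite{Rong} proved a non-collapsing theorem of this kind under a bound on the sectional curvature. We confirm both expectations with no bound on curvature or topology.

To state the results, let
\begin{equation}\label{e:u}
r(y)=\sup\{s\le1:\ |\Rm|\le s^{-2}\text{ on }B(y,s)\},\qquad u(y)=\min\{2\inj(y),\kappa r(y)\},
\end{equation}
where $\kappa=10^{-3}$, and put $\bu=\max u$. Where $M$ is collapsed with locally bounded curvature, $u$ is the length of the shortest geodesic loop.

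\begin{theorem}\label{t:main}
Suppose that the $M_j$ in \eqref{e:limit} are oriented and that $X$ has dimension three. Then the following hold.
\begin{enumerate}
\item For some constant $C$, we have $C^{-1}\Vol(M_j)\le\bu_j\le C\Vol(M_j)$.
\item $\lambda\ge0$.
\item If $\lambda=0$, then $u_j/\Vol(M_j)$ converges in measure to a constant, $\m$ is a constant multiple of the Hausdorff measure $\cH^3$, and $(X,d,\cH^3)$ is an $\RCD(0,3)$ space.
\end{enumerate}
\end{theorem}

In particular, for a negative Einstein metric, three independent directions force a fourth.

\begin{corollary}\label{c:main}
There is $\delta>0$ with the following property. Given $D>0$ and $0<\rho\le\delta$, consider the closed four-manifolds with $\Ric=-3g$ and diameter at most $D$ in which some ball of radius $\rho$ admits a $\delta$-splitting map to $\R^3$. Their volumes have a positive lower bound, and they have finitely many diffeomorphism types.
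\end{corollary}

The proof rests on a monotonicity formula which holds however $M$ is collapsed. Write the heat kernel based at $x$ as $p=(4\pi t)^{-3/2}e^{-f}$, with the normalization of dimension \emph{three}, and define
\begin{equation}\label{e:W}
\cW(x,t)=\int_M\big(t|\nabla f|^2+f-3-2\log u\big)\,p .
\end{equation}
Put $\rho_M=\frac1{100}\min\{1,\diam M\}$.

\begin{theorem}\label{t:mono}
There are universal constants $C,\beta>0$ such that every closed oriented Einstein four-manifold with $|\lambda|\le3$ carries a measurable field $Q$ of nonnegative symmetric tensors of trace one for which
\[
t\,\partial_t\cW(x,t)\le-2t^2\int_M\Big|\nabla^2f-\frac{g-Q}{2t}\Big|^2p+C\Big(\frac{\bu^2}{t}\Big)^{\beta}+C|\lambda|t
\]
whenever $x\in M$ and $\bu/\kappa\le\sqrt t\le\rho_M$.
\end{theorem}

Both error terms are integrable against $dt/t$. Thus $\Vol B(x,s)/(s^3u_s^2)$ is almost non-increasing in $s$, where $u_s$ is the geometric mean of $u$ at scale $s$.

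\begin{remark}
The entropy is that of Perelman and Ni \cite{Per,Ni}. On limit spaces, the gap between the Laplacian and the trace of the Hessian was studied in \cite{Han,BGHZ}, and an entropy corrected by the logarithm of the limit density appears in the work of Ren \cite{Ren}. Theorem~\ref{t:mono} holds on the manifold itself, down to the scale of the bubbles. This is essential here, because the upper Ricci bound is used at that scale.
\end{remark}

\subsection{Outline of the proof}

The idea is to apply the maximum principle to the length of the collapsing circle. The difficulty is that the circle is not defined inside the bubbles, whose number is not controlled.

In Section~\ref{s:reg} we show that the set on which $M$ fails to be collapsed with bounded curvature has polynomially small measure. The feature of dimension four that we use is that an Einstein metric with one parallel vector field is flat. Theorem~\ref{t:mono} is proved in Section~\ref{s:mono}, and part (1) of Theorem~\ref{t:main} in Section~\ref{s:three}. In Section~\ref{s:sub} we correct $u^2$ to a function $w$ which satisfies Bochner's inequality exactly wherever $M$ looks like $\R^3\times S^1$.

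The main step is in Section~\ref{s:screen}. Near the regular part of $X$, we show that $w$ stays a definite amount below its top level on a hypersurface which encloses all the bubbles. So they can all be cut off at once by truncating $w$ from below. This is a local counterpart of the positivity of mass for ALF spaces \cite{Min}. We obtain it by comparing the square term in Theorem~\ref{t:mono} with the capacity of the bubbles.

The statement fails at singular points: the Atiyah--Hitchin bubbles in \cite{Fos} have negative mass. In Section~\ref{s:cap} we prove that the relevant singular set has zero capacity, adapting the nondegeneration argument of Cheeger--Jiang--Naber \cite{CJN}. Section~\ref{s:proof} completes the proof, and Section~\ref{s:remarks} lists what is left open.

\section{Regularity without an energy bound}\label{s:reg}

\subsection{Conventions and known results}

Throughout, $M$ is a closed oriented Einstein four-manifold with $|\lambda|\le3$, and $V(x,s)=\Vol B(x,s)$. We write $A\lesssim B$ for $A\le CB$, and $\Psi(\delta)$ for any quantity which tends to $0$ with $\delta$. We put
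\[
e=u/r\in(0,\kappa].
\]
If $e(y)<\kappa$, then $u(y)$ is the length of a shortest geodesic loop at $y$, and such loops deform smoothly with the base point. The function $r$ is $1$-Lipschitz and $u$ is $2$-Lipschitz.

For $s\le r(y)/10$, let $\tilde B(y,s)\subset T_yM$ be the ball with the metric $\exp_y^*g$. It has bounded geometry to all orders at scale $s$. The average over $\tilde B(y,s)$ of the lift of a nonnegative function is $\lesssim$ its average over $B(y,s)$.

A harmonic map $\Phi:B(x,s)\to\R^k$ is \emph{$\delta$-splitting} if $|\nabla\Phi|\le C$ and
\[
\fint_{B(x,s)}\big(|\langle\nabla\Phi_a,\nabla\Phi_b\rangle-\delta_{ab}|+s^2|\nabla^2\Phi|^2\big)\le\delta .
\]
We use the following known results.

(A) A lower Ricci bound gives volume doubling, the Sobolev--Poincar\'e, maximal, mean value and Harnack inequalities, and cutoff functions with bounded Laplacian \cite{CC,SC}. For $t\le1$, $\epsilon\in(0,1)$ and $d=d(x,\cdot)$ one has \cite{LY,SC}
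\begin{equation}\label{e:gauss}
p\gtrsim_\epsilon\frac{\exp(-\frac{d^2}{(4-\epsilon)t})}{V(x,\sqrt t)},\qquad
t^k|\partial_t^kp|\lesssim_{\epsilon,k}\frac{\exp(-\frac{d^2}{(4+\epsilon)t})}{V(x,\sqrt t)},
\end{equation}
and $\sqrt t\,|\nabla f|\le C(K)$ on $B(x,K\sqrt t)$. The Green's function $G_B$ of a ball $B$ of radius $s\le\rho_M$ satisfies
\begin{equation}\label{e:green}
G_B(y,z)\lesssim\int_{d(y,z)}^{4s}\frac{\sigma\,d\sigma}{V(y,\sigma)},\qquad
G_B(y,z)\gtrsim\frac{\sigma^2}{V(y,\sigma)}\ \text{ if }d(y,z)\le\sigma,\ B(y,2\sigma)\subset B .
\end{equation}
Heat kernels and their time derivatives converge under measured Gromov--Hausdorff convergence.

(B) A pointed limit of manifolds with $\lambda_j\to0$ is $\RCD(0,4)$. It splits as $\R^k\times F$, with $F$ an $\RCD(0,4-k)$ space, exactly when there are $o(1)$-splitting maps to $\R^k$ on larger and larger balls \cite{CC,Gi}. A one-dimensional $\RCD$ space is a $1$-manifold, possibly with endpoints \cite{KL}. An $\RCD(0,N)$ space in which the balls around some point have measure $cs^N$ is a half-line, a line, or a cone over an $\RCD(N-2,N-1)$ space \cite{DG}.

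(C) A four-dimensional limit of our manifolds is non-collapsed. It is an orbifold with isolated singular points, and the convergence is smooth away from them \cite{CN}.

(D) The slicing theorem \cite[Theorem~1.23]{CN} holds with no lower volume bound. It says that for each $\epsilon>0$ there is $\delta>0$ as follows. Suppose that $\Ric\ge-\delta$ and that $\Phi:B(x,2)\to\R^2$ is $\delta$-splitting. Then there is a set of values of measure at most $\epsilon$ such that, for all $y\in B(x,1)$ with $\Phi(y)$ outside this set and all $s\le1$, some linear transform of $\Phi$ is $\epsilon$-splitting on $B(y,s)$.

\subsection{Almost parallel vector fields}

The curvature of an Einstein four-manifold satisfies
\begin{equation}\label{e:alg}
|\Rm(v,\cdot,\cdot,\cdot)|^2=\tfrac14|\Rm|^2|v|^2 .
\end{equation}

\begin{lemma}\label{l:parallel}
Let $s\le r(y)/10$, and let $Y$ be a vector field on $\tilde B(y,s)$ with $\fint|Y|^2\ge\frac14$ and $s^2\fint|\nabla Y|^2\le\epsilon^2$. Then $s^2|\Rm|\lesssim\epsilon$ on $B(y,s/2)$.
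\end{lemma}

\begin{proof}
We may assume that $s=1$ and that $\epsilon$ is small. Solve $\nabla^*\nabla Y_0=0$ with the boundary values of $Y$. Then $\nabla Y_0$ and $Y-Y_0$ are $O(\epsilon)$ in $L^2$. Since $\Rm$ is divergence free, $\Delta\nabla Y_0=\Rm*\nabla Y_0$. Hence $|\nabla^2Y_0|\lesssim\epsilon$ and $|Y_0|\ge\frac14$ on the half ball. Apply the Ricci identity and \eqref{e:alg}.
\end{proof}

\begin{lemma}\label{l:poincare}
If $e(y)\ge\epsilon$ and $r=r(y)<1$, then for every function $h$,
\[
\Big(\fint_{B(y,2r)}|\nabla h|^2\Big)^{1/2}\le C(\epsilon)\,r\Big(\fint_{B(y,4r)}|\nabla^2h|^{3/2}\Big)^{2/3}.
\]
\end{lemma}

\begin{proof}
Take a sequence of counterexamples, normalized so that $r$ and the left side equal $1$. The sequence is non-collapsed, so it subconverges to an orbifold. By the Sobolev--Poincar\'e inequality, $\nabla h$ converges to a parallel unit vector field on the regular part of $B(y,3)$. So this ball has no singular point, and it is flat by \eqref{e:alg}. The convergence is then smooth on it, which contradicts $r(y)=1$.
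\end{proof}

\subsection{The curvature radius}

\begin{lemma}\label{l:half}
The half-space $\R^2\times[0,\infty)$ is not a pointed limit of oriented Einstein four-manifolds with $\lambda_j\to0$.
\end{lemma}

\begin{proof}
Suppose that it is, with $x_j$ converging to a boundary point. By (D) there are splitting maps $\Phi_j$ to $\R^2$, and level sets $\Sigma_j$ meeting $B(x_j,\frac1{10})$, with the following property. For $y\in\Sigma_j\cap B(x_j,1)$ and $s\le1$, a linear transform $\Phi_{y,s}$ of $\Phi_j-\Phi_j(y)$ is $o(1)$-splitting on $B(y,s)$. So every rescaled limit based on $\Sigma_j$ has the form $\R^2\times F$. If $F$ has dimension two, then it is an oriented flat surface by (C). Thus $F$ is homogeneous, unless it is a $1$-manifold with an endpoint.

Fix a small $\delta_1>0$. Call a radius $s$ \emph{good} for $y\in\Sigma_j$ if
\begin{enumerate}
\item[(i)] $B(y,s)$ is $\delta_1s$-close to a ball in a homogeneous space $\R^2\times F$, and
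\item[(ii)] $\dist(z,\Sigma_j)\le|\Phi_{y,s}(z)|+\delta_1s$ for all $z\in B(y,s/2)$.
\end{enumerate}
Let $s(y)$ be the supremum of the radii below which all radii are good. It is bounded below for each fixed large $j$, by smoothness. Consider a limit $\R^2\times F$ along which $s(\cdot)$ stays bounded below. By (ii), the limit of $\Sigma_j$ is open as well as closed in a slice $\{a\}\times F$, so it is the whole slice. By (i), $F$ then has no endpoint.

Applied to the original sequence, this shows that $\inf s\to0$ on $\Sigma_j\cap B(x_j,\frac12)$. Choose $y_j$ which minimizes $s(y)/\dist(y,\partial B(x_j,1))$ up to a factor $1+o(1)$, and rescale so that $s(y_j)=1$. The same observation now shows that all radii in $[\frac12,2]$ are good for $y_j$ when $j$ is large. This is a contradiction.
\end{proof}

\begin{lemma}\label{l:poly}
There is a universal $N$ such that, if $e(y)\ge\epsilon$ and $R=r(y)<1$, then every function $h$ satisfies
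\[
\fint_{B(y,2R)}\big(\big||\nabla h|^2-1\big|+R^2|\nabla^2h|^2\big)\ge\epsilon^N .
\]
\end{lemma}

\begin{proof}
Suppose that this fails with $N=10n$ for a sequence $n\to\infty$. Choose $z$ in the closure of $B(y,R)$ with $|\Rm|(z)\ge R^{-2}$. By doubling, the corresponding average over $B(z,s)$ is $\lesssim\epsilon^{6n}$ for $\epsilon^nR/10\le s\le R$. If $r(z)\ge\epsilon^nR$, then Lemma~\ref{l:parallel} gives $\epsilon^{2n}\lesssim\epsilon^{3n}$, which is false for large $n$. So $r(z)<\epsilon^nR$.

We have $V(z,2R)\gtrsim\epsilon^4R^4$. So the logarithm of the Bishop--Gromov ratio at $z$ varies by at most $C\log(1/\epsilon)$ below scale $R$. By pigeonholing we can choose scales $s\in[\epsilon^{2n/3}R,\epsilon^{n/3}R]$ at which the rescaled manifolds converge to a space $Y$ whose balls around $z$ have measure $c\sigma^4$. The harmonic replacements of $h$ show that $Y=\R\times F$, and the balls in $F$ have measure $c'\sigma^3$. We consider the three possible dimensions of $F$.

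If $\dim F=3$, then $Y$ is smooth by (C), which contradicts $r(z)/s\to0$.

If $\dim F=2$, then $F$ is a cone over an interval, since a circle is never $\RCD(1,2)$. So $\R^2\times[0,\infty)$ is a tangent cone of $Y$, which contradicts Lemma~\ref{l:half}.

If $\dim F=1$, then $Y$ is a flat half-plane with density $\sigma^2$, where $\sigma$ is the distance to the boundary. The rescaled curvature tends to zero on $B(y,R)$, hence over some interior disc of $Y$. Over this disc, the local covers converge to a flat metric with a locally free isometric $\R^2$-action, and the limit density is the area element of the orbits \cite{Fu,CFG}. The quotient is flat, so O'Neill's tensor vanishes. The Ricci-flat equation then says that the area element is harmonic. But $\sigma^2$ is not harmonic.
\end{proof}

\begin{proposition}\label{p:measure}
There is a universal $\beta\in(0,\frac14)$ such that for $s\le\rho_M$,
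\begin{align}
\cE(x,s):=\Big(\fint_{B(x,s)}e^4\Big)^{1/2}&\lesssim(\bu/s)^{2\beta},\label{e:E}\\
\fint_{B(x,s)}\log^+\frac su&\lesssim1+\log^+\frac{s^4}{V(x,s)} .\label{e:log}
\end{align}
\end{proposition}

\begin{proof}
Let $b$ be a smooth function of the distance from a point at distance $10s$ from $x$. Choose it to equal this distance on $B(x,5s)$, with $|\nabla b|\lesssim1$ and $\Delta b\le C/s$ on $M$. For $\sigma\le s$, let $h$ be the heat evolution of $b$ at time $\sigma^2$. Then $|h-b|\lesssim\sigma$ and $-C/\sigma\le\Delta h\le C/s$. Testing against a cutoff shows that $|\Delta b|$ and $|\Delta h|$ have averages $\lesssim1/s$ on $B(x,4s)$. Integration by parts and Bochner's formula give
\[
\fint_{B(x,3s)}\big(|\nabla(h-b)|^2+\sigma^2|\nabla^2h|^2\big)\lesssim\sigma/s .
\]
By Lemma~\ref{l:poly} and the maximal inequality,
\begin{equation}\label{e:dist}
\Vol\{y\in B(x,s):\ e(y)\ge\epsilon,\ r(y)\le\sigma\}\lesssim\epsilon^{-N}(\sigma/s)^{1/2}\,V(x,s).
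\end{equation}
Since $e\ge\epsilon$ implies $r\le\bu/\epsilon$, we obtain \eqref{e:E} by taking $\epsilon$ to be a small power of $\bu/s$.

Next put $v=V(x,s)/s^4$. By \cite{CGT} we have $u\gtrsim v\min\{r,s\}$ on $B(x,s)$. So \eqref{e:dist} with $\epsilon=cv$ gives \eqref{e:log}.
\end{proof}

Cover $M$ by balls of radius $\sqrt t\le\rho_M$. Then \eqref{e:gauss} and \eqref{e:log} give, for all $R\ge0$,
\begin{equation}\label{e:tail}
\int_{M\setminus B(x,R)}\Big|\log\frac u{u(x)}\Big|\,p\lesssim\exp\Big(-\frac{R^2}{Ct}\Big)\Big(1+\Big|\log\frac t{u(x)^2}\Big|\Big).
\end{equation}

\section{The monotonicity formula}\label{s:mono}

We first define $Q$. If $e(y)<\kappa$, choose a shortest loop at $y$, with initial and final unit tangents $T_0$ and $T_1$, and put
\[
Q=\tfrac12(T_0\otimes T_0+T_1\otimes T_1).
\]
If $e(y)=\kappa$, put $Q=g/4$. Given $x$ and $t$, set
\begin{gather*}
H=\nabla^2f-\frac{g-Q}{2t},\qquad \cG(x,t)=t^2\int|H|^2p,\qquad E=\langle\nabla\log u,\nabla p\rangle-\langle Q,\nabla^2p\rangle,\\
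\Err(x,t)=\frac{\bu^2}t+\sum_{k\ge0}\exp(-c4^k)\,\cE(x,2^k\sqrt t),
\end{gather*}
where $c>0$ is a small universal constant. The function $E$ would vanish if $u$ were the length of a Killing field preserving $p$ and $Q$ were the projection onto it.

\begin{lemma}\label{l:error}
For $\bu/\kappa\le\sqrt t\le\rho_M$ we have
\[
t\int|E|\lesssim\Err(x,t),\qquad t\int Q(\nabla f,\nabla f)\,p\lesssim\frac{\bu^2}t .
\]
\end{lemma}

\begin{proof}
Let $B$ be a ball of radius $\sqrt t$ at distance $d$ from $x$, and put $\omega=V(x,\sqrt t)^{-1}\exp(-d^2/5t)$. By \eqref{e:gauss} and Bochner's formula,
\begin{equation}\label{e:hess}
\fint_{20B}|\nabla^2\partial_t^kp|^2\lesssim t^{-2-2k}\omega^2\qquad(0\le k\le3).
\end{equation}

Suppose that $e(y)<\kappa$ and that $u$ is differentiable at $y$. Let $h:[0,u]\to\R$ be the restriction of $p$ to the chosen loop. The first variation formula gives $\langle\nabla u,\nabla p\rangle=h'(u)-h'(0)$. So $E$ is the error in the trapezoid rule:
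\[
E=\frac1u\int_0^uh''-\frac{h''(0)+h''(u)}2,\qquad |E|\le u^2\sup|h''''| .
\]
Since $h(0)=h(u)$, we also have $Q(\nabla p,\nabla p)\le u^2\sup|h''|^2$.

On an Einstein manifold, the Hessian intertwines $\Delta$ with the Lichnerowicz Laplacian. So elliptic estimates on $\tilde B(y,R)$, with $R=\frac1{10}\min\{r(y),\sqrt t\}$, give
\[
\sup|h''|+R^2\sup|h''''|\lesssim A(y):=\sum_{k\le3}t^k\Big(\fint_{B(y,R)}|\nabla^2\partial_t^kp|^2\Big)^{1/2}.
\]
Since $R$ is $\frac1{10}$-Lipschitz in $y$, Fubini's theorem and \eqref{e:hess} give $\int_BA^2\lesssim t^{-2}\omega^2\Vol B$.

On $\{e=\kappa\}$, put instead $A=|\nabla p|/u+|\nabla^2p|$. The same $L^2$-bound holds. Indeed, $e\ge\kappa/2$ within distance $u/10$ of such a point, so Lemma~\ref{l:poincare} bounds the local averages of $|\nabla p|^2/u^2$ by the $\frac43$-power of the maximal function of $|\nabla^2p|^{3/2}$.

Thus $|E|\lesssim(e^2+\bu^2/t)A$ and $Q(\nabla p,\nabla p)\lesssim\bu^2A^2$ almost everywhere. Integrate over $B$, using Cauchy--Schwarz for the first bound and $p\gtrsim V(x,\sqrt t)^{-1}\exp(-d^2/3t)$ for the second. Then sum over a cover of $M$ with bounded overlap.
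\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mono}]
Write $\cW=W-2L$, where $L=\int p\log u$. Put $I=\int|\nabla f|^2p=\int(\Delta f)p$ and $\mathcal N=\int fp-\frac32$. The standard identities \cite{Ni} are
\begin{equation}\label{e:ni}
\mathcal N'=I-\frac3{2t},\qquad W=(t\mathcal N)',\qquad I'=-2\int|\nabla^2f|^2p-2\lambda I .
\end{equation}
Since $|g-Q|^2=2+|Q|^2\le3$, expanding $|H|^2$ gives
\[
W'\le-2t\int|H|^2p+2\int\langle Q,\nabla^2f\rangle p-2\lambda tI .
\]
On the other hand, $\nabla^2p=p\,(df\otimes df-\nabla^2f)$, so
\begin{equation}\label{e:L}
L'=-\int\langle Q,\nabla^2p\rangle-\int E=\int\langle Q,\nabla^2f\rangle p-\int Q(\nabla f,\nabla f)p-\int E .
\end{equation}
The terms $\langle Q,\nabla^2f\rangle$ cancel in $W'-2L'$. As $tI\lesssim1$, Lemma~\ref{l:error} gives
\begin{equation}\label{e:mono}
t\,\partial_t\cW\le-2\cG+C\Err(x,t)+C|\lambda|t .
\end{equation}
Finally, $\Err\lesssim(\bu^2/t)^\beta$ by \eqref{e:E}, after covering the larger balls by balls of radius $\sqrt t$.
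\end{proof}

We record three further estimates, which follow from \eqref{e:gauss}, \eqref{e:tail} and $\tr H=\Delta f-\frac3{2t}$:
\begin{equation}\label{e:rough}
W,\ \mathcal N=\log\frac{V(x,\sqrt t)}{t^{3/2}}+O(1),\qquad
|L-\log u(x)|\lesssim1+\Big|\log\frac t{u(x)^2}\Big|,\qquad
|t\mathcal N'|\lesssim\cG^{1/2}.
\end{equation}

\section{Three-dimensional limits}\label{s:three}

In this section we relate $u$ to the volume, and pass to the limit in the monotonicity formula.

\begin{definition}
A ball $B(x,\rho)$ in $M$ is \emph{$\delta$-flat} if $\rho<\delta\rho_M$ and $B(x,\rho/\delta)$ has pointed Gromov--Hausdorff distance less than $\delta\rho$ from a ball in $\R^3$. Its \emph{density} is $V(x,\rho)/(\frac43\pi\rho^3)$. We use the same terms in $(X,d,\m)$.

A point $y\in M$ is \emph{$(\epsilon,\ell)$-cylindrical} if $(B(y,\ell/\epsilon),\ell^{-2}g)$ is $\epsilon$-close in $C^{[1/\epsilon]}$ to a ball in $\R^3\times\R/\mathbb Z$. In that case $|u(y)/\ell-1|\le\Psi(\epsilon)$.
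\end{definition}

\begin{lemma}\label{l:density}
For each $\epsilon>0$ there is $\delta>0$ such that every $\delta$-flat ball $B(x,\rho)\subset M$, of density $\Theta$, has the following properties.
\begin{enumerate}
\item $|W(y,\rho^2)-\log\Theta|\le\epsilon$ for $y\in B(x,10\rho)$.
\item Outside a set of measure $\epsilon V(x,\rho)$, every point of $B(x,\rho/\epsilon)$ is $(\epsilon,\ell)$-cylindrical for some $\ell$ with $|\ell/\Theta-1|\le\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $\rho=1$, and let $\delta\to0$. The limit measure on $\R^3$ is a multiple of Lebesgue measure. So (1) follows from the convergence of heat kernels and the formula $I=-\int\partial_tp\,\log p$.

For (2), take an $o(1)$-splitting map $\Phi$ to $\R^3$ on a large ball, and write $g^{ab}=\langle\nabla\Phi_a,\nabla\Phi_b\rangle$. Outside a set of relative measure $o(1)$, the maximal function of $|\nabla^2\Phi|^2$ is $o(1)$. Fix such a point $y$. After an almost isometric affine change, we have $\Phi(y)=0$ and, by the Poincar\'e inequality,
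\[
\fint_{B(y,s)}|g^{ab}-\delta_{ab}|\le o(1)\,s\qquad(s\le2).
\]
Let $s_1$ be the least number such that $|\Phi|\ge d(y,\cdot)-s/10$ on $B(y,2s)$ for all $s\in[s_1,1]$. Then $0<s_1=o(1)$. The limit at scale $s_1$ is $\R^3\times F$, where $F$ is compact and is not a point. By (C), $F$ is a circle and $y$ is $(o(1),\ell)$-cylindrical for some $\ell\asymp s_1$.

It remains to compare $\ell$ with $\Theta$. Let $\chi\ge0$ be a radial bump function of integral one on the unit ball of $\R^3$, with $\chi(0)>0$. Put $\chi_s=s^{-3}\chi(\cdot/s)$ and $m(s)=\int_{B(y,2s)}\chi_s(\Phi)$. We have $\partial_s\chi_s=\Delta\psi_s$, where $\psi_s$ is supported in the ball of radius $s$ and $|\partial^2\psi_s|\lesssim s^{-4}$. Since $\int g^{ab}\partial_a\partial_b\psi_s(\Phi)=0$, we get $|m'|\le o(1)\,m$ on $[s_1,1]$. Finally, $m(1)/\Theta\to1$ and $m(s_1)/\ell\to1$.
\end{proof}

For the rest of this section, $M_j\to X$ is as in Theorem~\ref{t:main}, and $v_j=\Vol M_j$. Then $v_j\to0$, and hence $\bu_j\to0$.

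\begin{proof}[Proof of Theorem~\ref{t:main}(1)]
The lower bound follows from Lemma~\ref{l:density}. For the upper bound, let $u_j(y_j)=\bu_j$ and fix a small $t_1>0$. By Theorem~\ref{t:mono} and \eqref{e:rough},
\[
\cW(y_j,t_1)\le\cW(y_j,\kappa^{-2}\bu_j^2)+C\le-\log\bu_j+C .
\]
Since $W(y_j,t_1)\ge\log v_j-C$, this gives
\begin{equation}\label{e:Llower}
2L(y_j,t_1)\ge\log\bu_j+\log v_j-C .
\end{equation}
Finitely many $\delta$-flat balls cover all but an arbitrarily small part of $\m$. By Lemma~\ref{l:density}, $u_j\le Cv_j$ on a set of $p$-measure at least $\frac34$. So $2L(y_j,t_1)\le\frac32\log v_j+\frac12\log\bu_j+C$. Together with \eqref{e:Llower}, this gives $\bu_j\le Cv_j$.
\end{proof}

It now follows from \eqref{e:Llower} that $\log(u_j/v_j)$ is bounded in $L^1(\m_j)$. By the heat kernel estimates, the functions $\cW_j+\log v_j$ are locally bounded and equicontinuous for $t>0$. We pass to a subsequence along which they converge to a continuous function $\cW_\infty$ on $X\times(0,t_1]$. For a suitable $C_0$, put
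\[
\Gamma(x;a,b)=\cW_\infty(x,a)-\cW_\infty(x,b)+C_0(b-a),\qquad \phi(x)=-\lim_{t\to0}\cW_\infty(x,t).
\]
If $x_j\to x$ and $a<b$, then Theorem~\ref{t:mono} gives
\begin{equation}\label{e:Gamma}
\limsup_{j\to\infty}\int_a^b\cG_j(x_j,t)\frac{dt}t<\Gamma(x;a,b).
\end{equation}
In particular, $\phi:X\to[-\infty,\infty)$ is well defined and upper semicontinuous. If $\phi(x)>-\infty$, then $\Gamma(x;0,t)\to0$ as $t\to0$. By \eqref{e:rough} and the bound on $\bu_j$,
\begin{equation}\label{e:upper}
\m(B(x,s))\le C\exp(-\phi(x))\,s^3 .
\end{equation}

\section{A subharmonic function on the cylindrical region}\label{s:sub}

At an $(\epsilon,\ell)$-cylindrical point $y$ with $\epsilon$ small, the shortest loop $c:[0,1]\to M$ is unique up to orientation. Let $A$ be its holonomy, and put $a=|A-\mathrm{Id}|$. The loops come from a Killing field only approximately, so $u^2$ satisfies Bochner's inequality only up to errors. The next proposition removes these errors.

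\begin{proposition}\label{p:sub}
There are universal constants $K_1,K_2,\epsilon_0,c>0$ with the following property. For a constant $\theta>0$, put
\[
w=\frac{u^2}{\theta^2}+K_1a^2+K_2\theta^4\int_0^1|\Rm|^2(c(s))\,ds,\qquad Y=\frac{\dot c(0)}\theta .
\]
Then at every $(\epsilon_0,\ell)$-cylindrical point with $\theta/2\le\ell\le2\theta$,
\begin{equation}\label{e:sub}
\Delta w\ge c\Big(\frac{a^2}{\theta^2}+|\nabla Y|^2\Big)-2\lambda\frac{u^2}{\theta^2}.
\end{equation}
\end{proposition}

\begin{proof}
Rescale so that $\theta=1$. Put
\[
q_0^2=\int_0^1|\Rm|^2,\qquad q_1^2=\int_0^1|\nabla\Rm|^2,\qquad q^2=q_0^2+q_1^2 .
\]
Then $|\Rm|\lesssim q$ along the loop. Also $a$, $q$ and $|\nabla^2\Rm|$ are $O(\epsilon_0)$.

Move the base point along geodesics in orthonormal directions $v_i$. Let $J_i$ be the variation fields of the loop, and $\tau_i$ their accelerations. In a parallel frame, $J_i$ is the Jacobi field from $v_i$ to $A^{-1}v_i$. The field $\tau_i$ vanishes at both ends, and solves the Jacobi equation with a source of size $O(|\nabla\Rm|+|\Rm||J_i'|)$. Hence
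\[
|J_i-v_i|+|J_i'|\lesssim a+q,\qquad |\tau_i|\lesssim q_1+\epsilon_0q .
\]
In particular $|\nabla Y|\lesssim a+q$. By the second variation formula,
\begin{equation}\label{e:s1}
\Delta u^2=2\sum_i\int_0^1\big(|J_i'|^2-\Rm(J_i,\dot c,\dot c,J_i)\big)\ge\tfrac32a^2-2\lambda u^2-Cq^2 .
\end{equation}

Let $P_s$ denote parallel transport along the loop. Up to sign,
\[
\nabla_{v_i}A=A\int_0^1P_s^{-1}\Rm(\dot c,J_i)P_s\,ds=A\,\Rm_y(\dot c(0),v_i)+O(q_1+\epsilon_0q).
\]
So $|\nabla A|^2\ge cq_0^2-Cq_1^2$, by \eqref{e:alg}. Differentiating the integral once more produces terms of the form $\nabla\Rm$, $\Rm*J_i'$, $\Rm*\tau_i$ and $\Rm*\Rm$. Thus $|\Delta A|\lesssim q_1+\epsilon_0q$, and
\begin{equation}\label{e:s2}
\Delta a^2\ge cq_0^2-Cq_1^2-Ca(q_1+\epsilon_0q).
\end{equation}

Finally, let $\varphi=|\Rm|^2$. Then $\Delta\varphi\ge2|\nabla\Rm|^2-C|\Rm|^3$ and $|\nabla\varphi|+|\nabla^2\varphi|\lesssim\epsilon_0(|\Rm|+|\nabla\Rm|)$. So
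\begin{equation}\label{e:s3}
\Delta q_0^2=\sum_i\int_0^1\big(\nabla^2\varphi(J_i,J_i)+d\varphi(\tau_i)\big)\ge2q_1^2-C\epsilon_0(a^2+q^2).
\end{equation}
Add \eqref{e:s1}, $K_1$ times \eqref{e:s2}, and $K_2$ times \eqref{e:s3}. Choose first $K_1$ large, then $K_2$ large, and then $\epsilon_0$ small. The result is $\Delta w\ge a^2+cq^2-2\lambda u^2$.
\end{proof}

\section{Screening of the bubbles}\label{s:screen}

Fix a constant $C_1$. In this section we work on a ball $B(y,4\rho)\subset M$, with a constant $\theta>0$ such that
\begin{equation}\label{e:star}
\bu\le C_1\theta,\qquad\theta\le\delta\rho,\qquad\rho\le\delta\rho_M,\qquad
\cW(\cdot,\rho^2)\ge-\log\theta-\delta\ \text{ on }B(y,4\rho).
\end{equation}
The parameter $\delta$ will be chosen last. For comparison, $\cW(\cdot,t)\to-\log\ell$ as $t\to\infty$ on the product of $\R^3$ with a circle of length $\ell$.

\subsection{Points near the top level}

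\begin{lemma}\label{l:volume}
Assume \eqref{e:star}, and let $z\in B(y,4\rho)$ satisfy $u(z)\ge\theta/2$. Then for $\theta\le s\le\sigma\le\rho$,
\[
V(z,s)\lesssim\theta s^3,\qquad V(z,\sigma)\gtrsim(\sigma/s)^{5/2}V(z,s).
\]
\end{lemma}

\begin{proof}
By \eqref{e:rough}, $\cW(z,\kappa^{-2}\bu^2)\le-\log\theta+C$. So Theorem~\ref{t:mono} gives $\cW\le-\log\theta+C$ at later times, and $\int\cG\,dt/t\le C$ up to time $\rho^2$. The first fact gives $W\le\log\theta+C$. The second gives $|\mathcal N(\sigma^2)-\mathcal N(s^2)|\lesssim1+\sqrt{\log(\sigma/s)}$. Now use \eqref{e:rough} again.
\end{proof}

\begin{lemma}\label{l:class}
For each $\epsilon>0$ there are $\Lambda$ and $\delta$ as follows. Under \eqref{e:star}, every $z\in B(y,4\rho)$ with $u(z)\ge\frac34\theta$ and $e(z)\le1/\Lambda$ is $(\epsilon,\ell)$-cylindrical for some $\ell\le(1+\epsilon)\theta$.
\end{lemma}

\begin{proof}
Rescale so that $\theta=1$, and let $\Lambda\to\infty$ and $\delta\to0$. The manifolds subconverge smoothly to a complete oriented flat manifold with bounded injectivity radius. By \eqref{e:tail}, $\cW(z,t)$ passes to the limit. So Theorem~\ref{t:mono} gives $\liminf_{t\to\infty}\cW(z,t)\ge0$ there.

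The injectivity radius of a complete flat manifold is bounded below, so \eqref{e:rough} shows that the limit has at least cubic volume growth. It is therefore the quotient of $\R^3\times\R$ by a screw motion, with some translation length $\ell$. The rotation has finite order $k$, because the injectivity radius is bounded. As $t\to\infty$ we have $W\to\log\ell$ and $L\to\log k\ell$. Hence $k^2\ell\le1$. Since $\frac34\le u(z)\le k\ell$, we get $k=1$ and $\ell\le1$.
\end{proof}

Let $\eta_1>0$ be a small universal constant, to be fixed in Lemma~\ref{l:radius}. Define
\[
Z_1=\{e\ge1/\Lambda,\ u\ge(1-\eta_1)\theta\},\qquad Z=Z_1\cup\{u\le(1-\eta_1)\theta\}.
\]
By Lemma~\ref{l:class}, we can fix $\Lambda$ such that Proposition~\ref{p:sub} applies on $B(y,4\rho)\setminus Z$, with
\begin{equation}\label{e:wclose}
|w-u^2/\theta^2|\le\eta_1/10,\qquad w\le1+\eta_1 .
\end{equation}

\begin{lemma}\label{l:radius}
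If $B(z,s)\subset B(y,4\rho)\setminus Z$, then $r(z)\ge s/100$.
\end{lemma}

\begin{proof}
If not, let $z'$ maximize $\dist(z',\partial B(z,s))/r(z')$, and put $R=r(z')$. Then $B(z',50R)\subset B(z,s)$, and $r\ge R/2$ on this ball. The oscillation of $w$ there is at most $4\eta_1$. Testing \eqref{e:sub} against a cutoff gives $R^2\fint_{B(z',10R)}|\nabla Y|^2\lesssim\eta_1+R^2$, with a universal constant. The field $Y$ is single valued on the local covers. So Lemma~\ref{l:parallel} gives $R^2|\Rm|\lesssim\sqrt{\eta_1}+R$ on $B(z',2R)$. For small $\eta_1$, this contradicts $r(z')=R$.
\end{proof}

\subsection{The screening estimate}

From now on, constants may depend on $C_1$ and $\Lambda$.

\begin{proposition}\label{p:screen}
There are $D$ and $\delta$, depending only on $C_1$, such that if \eqref{e:star} holds and $\dist(y,Z)=D\theta$, then $w(y)\le1-D^{-2}$.
\end{proposition}

\begin{proof}
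Suppose that $w(y)>1-D^{-2}$. We take $D$ large, and then $\delta$ so small that every term $\Psi(\delta)$ is at most $D^{-2}$.

\medskip\noindent\textbf{Step 1: a superharmonic function.}
Let $h_1$ be the capacitary potential in $B(y,4\rho)$ of the closed $\theta$-neighborhood of $Z_1\cap B(y,3\rho)$. On $B(y,3\rho)$, put $\xi=\min\{\eta_1,\,1-w+h_1\}$ outside $Z$, and $\xi=\eta_1$ on $Z$. By \eqref{e:wclose}, $\xi=\eta_1$ on a $c\theta$-neighborhood of $Z$. So $\Delta\xi\le C$ weakly, by \eqref{e:sub}.

By \eqref{e:E} and Lemma~\ref{l:class}, $\xi\ge-\Psi(\delta)$ outside a set of relative measure $\Psi(\delta)$. The mean value inequality then gives $\xi\ge-\Psi(\delta)$ on all of $B(y,2\rho)$. Add to $\xi$ a small constant and a multiple of the torsion function of the ball, which is $O(\rho^2)$, and divide by $\eta_1$. We obtain a superharmonic function $h\ge0$ on $B(y,2\rho)$, with $h\ge1$ within distance $c\theta$ of $Z$, and
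\begin{equation}\label{e:eta}
\eta:=h(y)\lesssim h_1(y)+D^{-2}.
\end{equation}
By \eqref{e:green}, the measure $\mu=-\Delta h$ satisfies
\begin{equation}\label{e:mu}
\mu(B(y,s))\lesssim\eta\,s^{-2}V(y,s)\qquad(s\le\rho).
\end{equation}

Let $z\in Z$ be nearest to $y$, so that $u(z)\ge\theta/2$. By \eqref{e:green} and Lemma~\ref{l:volume}, the Green's function of $B(z,\rho)$ with pole $z$ is $\lesssim\theta^{-2}$ on $\partial B(z,c\theta)$ and is $\gtrsim D^{-1}\theta^{-2}$ at $y$. Hence
\begin{equation}\label{e:etalower}
\eta\gtrsim D^{-1}.
\end{equation}

\medskip\noindent\textbf{Step 2: the square term controls the capacity.}
We claim that
\begin{equation}\label{e:gain}
h_1(y)\lesssim\int_{cD^2\theta^2}^{\rho^2}\cG(y,t)\frac{dt}t+D^{-2}.
\end{equation}
Let $s\in[D\theta/2,4\rho]$ and $t\in[c_2s^2,2c_2s^2]$, where $c_2$ is a small constant. Put $\zeta=t|\nabla f|^2-f$. Then $\nabla\zeta=2tH(\nabla f)-Q(\nabla f)$, so Lemma~\ref{l:error} gives
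\[
s^2\fint_{B(y,8s)}|\nabla\zeta|^2\lesssim\cG(y,t)+\theta^2/s^2 .
\]
Let $\bar\zeta$ be the average of $\zeta$ over $B(y,\sqrt t)$. By \eqref{e:gauss}, we can fix $c_2$ such that
\[
\bar\zeta-\zeta\ge2-t|\nabla f|^2\qquad\text{outside }B(y,s/4).
\]

Consider a point $z\in Z_1$ within distance $\theta$ of the annulus $\{s\le d(y,\cdot)\le2s\}$. The ball $B_z=B(z,2r(z))$ has radius $\asymp\theta$ and volume $\asymp\theta^4$. Either $\bar\zeta-\zeta$ or $t|\nabla f|^2$ has average at least $1$ on $B_z$.

For the balls of the first kind, mollify $(\bar\zeta-\zeta)^+$ at scale $C\theta$ by a partition of unity, and multiply by a cutoff at scale $s$. The result is $\gtrsim1$ on all these balls. By the Poincar\'e inequality, its energy is $\lesssim\int_{B(y,8s)}|\nabla\zeta|^2$.

For a ball of the second kind, Lemma~\ref{l:poincare} gives $t\theta^2\fint_{2B_z}|\nabla^2f|^2\gtrsim1$. Since $\theta^2/t$ is small, it follows that $t\int_{2B_z}|H|^2\gtrsim\theta^2$. This dominates the capacity of $10B_z$. We sum over a subcover with bounded overlap.

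So the part of the $\theta$-neighborhood of $Z_1$ which lies in the annulus has capacity
\[
\lesssim s^{-2}V(y,s)\big(\cG(y,t)+\theta^2/s^2\big).
\]
This also bounds the mass of $-\Delta h_1$ in the annulus. By Lemma~\ref{l:volume}, the Green's function with pole $y$ is $\lesssim s^2/V(y,s)$ there. Averaging in $t$ and summing over dyadic $s$ proves \eqref{e:gain}.

\medskip\noindent\textbf{Step 3: $\eta$ is small.}
By Lemmas~\ref{l:radius} and~\ref{l:class}, $y$ is $(\Psi(D^{-1}),\ell)$-cylindrical. By our assumption, $\ell\ge(1-\Psi(D^{-1}))\theta$. So $\cW(y,T\theta^2)\le-\log\theta+\Psi(D^{-1})$ for some $T$ which tends to infinity slowly with $D$. Theorem~\ref{t:mono}, \eqref{e:gain} and \eqref{e:eta} now give $\eta\le\Psi(D^{-1})$.

The remaining steps repeat this argument with errors of order $o(\eta)$.

\medskip\noindent\textbf{Step 4: the error term.}
Let $s\in[D\theta/4,\rho/100]$. On $B(y,8s)$, the harmonic part of $h$ is at most $\eta$ at $y$. So it is at most $\frac12$ on $B(y,4s)$, by Harnack's inequality. For each $z\in Z\cap B(y,2s)$, the Green potential of $\mu$ is therefore at least $\frac12$ on $B(z,c\theta)$. Averaging over this ball and using \eqref{e:green}, we find $\sigma\in[c\theta,64s]$ with
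\begin{equation}\label{e:stop}
\frac{\sigma^2\mu(B(z,\sigma))}{V(z,\sigma)}\gtrsim(\theta/\sigma)^\beta .
\end{equation}
By \eqref{e:mu} and Bishop--Gromov, this implies
\begin{equation}\label{e:size}
(\sigma/s)^2(\theta/\sigma)^\beta\lesssim\eta .
\end{equation}

Choose disjoint balls $B_i=B(z_i,\sigma_i)$ of this kind such that the $5B_i$ cover $Z\cap B(y,2s)$. On $10B_i$ we use \eqref{e:E}. Elsewhere we use $e\lesssim\theta/\min\{s,\dist(\cdot,Z)\}$, which follows from Lemma~\ref{l:radius}, and we sum over dyadic annuli around the $z_i$. This gives
\[
\int_{B(y,s)}e^4\lesssim(\theta/s)^4V(y,s)+\sum_i(\theta/\sigma_i)^{4\beta}\Big(1+\log^+\frac s{\sigma_i}\Big)\Vol B_i .
\]
Now use \eqref{e:stop} and \eqref{e:mu}, and then \eqref{e:size}:
\begin{align*}
\cE(y,s)^2&\lesssim(\theta/s)^4+\eta\,\max_i\,(\sigma_i/s)^{2-\beta}(\theta/\sigma_i)^{3\beta}\\
&\lesssim(\theta/s)^4+\eta^{2-3\beta/2}(\theta/s)^{2\beta}.
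\end{align*}
For $s\le D\theta/4$ we have $\cE(y,s)\lesssim D^{-2}$, and for $s\ge\rho/100$ we have $\cE(y,s)\le\Psi(\delta)$. In view of \eqref{e:etalower}, for every $t_0\ge\kappa^{-2}\bu^2$,
\begin{equation}\label{e:errsum}
\int_{t_0}^{\rho^2}\Err(y,t)\frac{dt}t\lesssim\frac{\theta^2}{t_0}+\eta^{1+\beta/4}.
\end{equation}

\medskip\noindent\textbf{Step 5: the initial value.}
In this step we rescale so that a small multiple of $D\theta$ becomes $1$. We put
\[
\epsilon=u(y)\asymp D^{-1},\qquad\varpi=\eta^{1/2},\qquad t_0=\epsilon\,\eta^{-1/4}.
\]
By \eqref{e:etalower}, $t_0\lesssim\epsilon^{3/4}$. So for $t\le t_0$, the part of the heat kernel outside a fixed small ball contributes less than any power of $\epsilon$ to the integrals below; for $L$ this uses \eqref{e:tail}.

Near $y$ the function $h_1$ is harmonic. We may also assume that $\xi=1-w+h_1$ on $B(y,10)$. Indeed, $w$ and $h_1$ have bounded gradients at this scale, by Lemma~\ref{l:radius} and the formulas of Section~\ref{s:sub}, while the average of $h$ is $\lesssim\eta$. For the gradient of $u$, note that $|\nabla u|\le a$, and that $a\lesssim\epsilon$ because $\fint a^2\lesssim\epsilon^2$ by \eqref{e:sub} and $|\nabla A|\lesssim\epsilon\sup|\Rm|$.

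So \eqref{e:sub} and \eqref{e:mu} give $\fint(\epsilon^{-2}a^2+|\nabla Y|^2)\lesssim\eta$ near $y$. By Lemma~\ref{l:parallel}, the curvature and its derivatives are $O(\varpi)$. The bound on $\nabla A$ then gives $a\lesssim\varpi\epsilon$.

Take normal coordinates $(x',x_4)$ on $\tilde B(y,1)$, with the loop along the $x_4$-axis, and let $\gamma$ be the local deck transformation of the loop. In $C^4$, the metric is $O(\varpi)$-close to Euclidean. For $|n|\epsilon\le\frac12$, the map $\gamma^n$ is $O(\varpi)$-close to translation by $n\epsilon$ along the axis. For a bump function $\chi$ with small fixed support, define
\[
\Phi(z)=\frac{\sum_n\chi(x_4(\gamma^nz))\,x'(\gamma^nz)}{\sum_n\chi(x_4(\gamma^nz))}\in\R^3 .
\]
Near the origin, $\Phi$ is $\gamma$-invariant and $O(\varpi)$-close to $x'$ in $C^4$. After an affine change, $\Phi(0)=0$ and the $\nabla\Phi_a(0)$ are orthonormal.

Let $J$ be the Jacobian of $\Phi$, and let $\varrho(b)$ be the integral of $J^{-1}$ over one period of the fiber $\Phi^{-1}(b)$. Differentiating under the integral along horizontal lifts shows that the first two derivatives of $\log\varrho$ are $O(\varpi)$. The fibers have curvature $O(\varpi)$, so
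\[
u=(1+O(\varpi\epsilon))\,J\,\varrho(\Phi).
\]
Since $\Delta\log(J\varrho(\Phi))=O(\varpi)$, it follows that
\begin{equation}\label{e:L0}
L(y,t)\ge\log\epsilon-C\varpi t_0\qquad(t\le t_0).
\end{equation}

Define $\psi$ on a small fixed ball around $y$ as the minimum of $|\Phi|^2$ over the lifts, and put $\psi=d(y,\cdot)^2$ elsewhere. We have $\Delta|\Phi|^2=6$ at the origin and $\Delta^2|\Phi|^2=O(\varpi)$. By lifting Brownian motion, and by the coarea formula, at time $t_0$ we get
\[
\int\psi\,p\le6t_0+C\varpi t_0^2,\qquad\int\exp\Big(-\frac\psi{4t_0}\Big)\le(1+C\varpi t_0)\,\varrho(0)(4\pi t_0)^{3/2}.
\]
Jensen's inequality bounds $-\int p\log p$ by $\frac1{4t_0}\int\psi p+\log\int\exp(-\psi/4t_0)$. So $\mathcal N(y,t_0)\le\log\epsilon+C\varpi t_0$. Together with \eqref{e:ni} and \eqref{e:L0}, this gives
\[
\frac1{t_0}\int_0^{t_0}\cW(y,t)\,dt\le-\log\epsilon+C\varpi t_0 .
\]

For $C\epsilon^2\le t\le t_0$, formula \eqref{e:mono} gives $\cW(y,t)\ge\cW(y,t_0)-C\epsilon^2/t$. For smaller $t$ we use \eqref{e:rough}. Hence
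\begin{equation}\label{e:initial}
\cW(y,t_0)+\log u(y)\le C\Big(\varpi t_0+\frac{\epsilon^2}{t_0}\log\frac1\epsilon\Big)\lesssim\eta^{9/8}.
\end{equation}
The left side is scale invariant. Note also that $\theta^2/t_0\lesssim\eta^{5/4}$.

\medskip\noindent\textbf{Step 6: conclusion.}
At $y$ we have $w=u^2/\theta^2+O(D^{-2})$, so $\log(\theta/u(y))\le CD^{-2}$. Integrate \eqref{e:mono} from $t_0$ to $\rho^2$, and use \eqref{e:star}, \eqref{e:errsum} and \eqref{e:initial}. This gives
\[
\int_{t_0}^{\rho^2}\cG(y,t)\frac{dt}t\lesssim D^{-2}+\eta^{1+\beta/4}.
\]
By \eqref{e:eta} and \eqref{e:gain}, $\eta\lesssim D^{-2}+\eta^{1+\beta/4}$. By Step~3, $\eta\lesssim D^{-2}$. For large $D$, this contradicts \eqref{e:etalower}.
\end{proof}

\section{Capacity of the singular set}\label{s:cap}

We return to the limit $X$. Given $\delta,\theta>0$, define
\begin{equation}\label{e:S}
S=\{x\in X:\ \phi(x)\ge\log\theta,\text{ and no ball centered at $x$ is $\delta$-flat}\}.
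\end{equation}
This set is closed.

\begin{proposition}\label{p:cap}
The set $S$ has zero capacity in $X$.
\end{proposition}

\subsection{Splitting functions}

For $x\in X$, we write $x_j\in M_j$ for points converging to $x$. For a harmonic function $z$, put
\[
\cD(z;x,s)=s^2\fint_{B(x,s)}|\nabla^2z|^2 .
\]
All radii in this section are small.

\begin{lemma}\label{l:two}
For $\tau\in(0,1)$ there are $c,C>0$ as follows. Put $\Gamma_s(x)=\Gamma(x;cs^2,2cs^2)$. Suppose that $\tau s\le d(x,y)\le s$ and that $\Gamma_s(x)+\Gamma_s(y)$ is sufficiently small. Then for large $j$ there is a harmonic function $z$ on $B(x_j,2s)$ with
\[
\fint|\nabla z|^2=1,\qquad\cD(z;x_j,2s)\le C\big(\Gamma_s(x)+\Gamma_s(y)\big),\qquad|z(x_j)-z(y_j)|\ge s/C .
\]
\end{lemma}

\begin{proof}
By \eqref{e:Gamma}, there is $t\in[cs^2,2cs^2]$ with $\cG(x_j,t)+\cG(y_j,t)\lesssim\Gamma_s(x)+\Gamma_s(y)$. Let $F$ be the difference of the functions $f$ based at $x_j$ and at $y_j$. The tensor $Q$ does not depend on the base point, so $\nabla^2F$ is the difference of the two tensors $H$. Thus $s^4\fint_{B(x_j,8s)}|\nabla^2F|^2\le C(\Gamma_s(x)+\Gamma_s(y))$.

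If $c$ is small, then \eqref{e:gauss} gives $|F(x_j)-F(y_j)|\ge1$, and we also have $|\nabla F|\le C/s$. Replace $F$ by the harmonic function on $B(x_j,8s)$ with the same boundary values. By Bochner's formula, the correction is controlled in $W^{2,2}(B(x_j,4s))$ by the $L^2$-norm of $\Delta F$. Normalizing the gradient gives $z$.
\end{proof}

\begin{lemma}\label{l:notwo}
There is $\delta_2>0$ such that, if $x\in S$, $s\le\delta_2$ and $\Gamma(x;0,s^2)\le\delta_2$, then for large $j$ the ball $B(x_j,s)$ has no $\delta_2$-splitting map to $\R^2$.
\end{lemma}

\begin{proof}
Take counterexamples with $\delta_2\to0$ and $j$ very large. Rescale at a radius $o(s)$, chosen so that the splitting persists. Then $X$ and $M_j$ converge to the same space $\R^2\times F$, and the rescaled $\bu_j$ tend to $0$. So $F$ has dimension at most one, and it has no endpoint by Lemma~\ref{l:half}. By \eqref{e:Gamma} and \eqref{e:rough}, the limit has cubic volume growth. So $F=\R$, and $x$ is the center of a $\delta$-flat ball. This contradicts $x\in S$.
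\end{proof}

\begin{lemma}\label{l:decay}
There is a power of two $K=K(\delta_2)$ as follows. Suppose that none of the balls $B(x,2^{-k}s)\subset M$ with $2^k\le4K$ has a $\delta_2$-splitting map to $\R^2$. Let $z'$ be an $\epsilon$-splitting function on $B(x,s)$, with $\epsilon$ small, and let $z$ be harmonic there with $|\nabla z|\le C$. Then
\[
\cD(z;x,s/K)\le\tfrac12\cD(z;x,s)+C'\cD(z';x,s).
\]
Moreover, for some constant $b$, we have $|\nabla(z-bz')|^2\lesssim\cD(z;x,s)+\cD(z';x,s)$ on $B(x,s/4)$.
\end{lemma}

\begin{proof}
We omit $x$ from the notation. Let $v$ be harmonic on $B(\sigma)$, where $\sigma=2^{-k}s$. Choose $b$ such that $\nabla(v-bz')$ is $L^2$-orthogonal to $\nabla z'$. If $\fint|\nabla(v-bz')|^2$ were much larger than $\cD(v-bz';\sigma)$, then $z'$ and a multiple of $v-bz'$ would form a $\delta_2$-splitting map on $B(\sigma/2)$. So the mean value inequality gives
\begin{equation}\label{e:P}
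\sup_{B(\sigma/4)}|\nabla(v-bz')|^2\lesssim\cD(v;\sigma)+\cD(z';\sigma)\sup_{B(\sigma)}|\nabla v|^2 .
\end{equation}
This proves the last assertion.

Put $P(\sigma)=\min_b\sup_{B(\sigma)}|\nabla(z-bz')|^2$, and let $v=z-bz'$ realize $P(4\sigma)$. By Bochner's formula and \eqref{e:green},
\[
P(\sigma/4)\le(1+C\sigma^2)P(4\sigma)-c\,\cD(v;\sigma).
\]
Combining this with \eqref{e:P} gives $P(\sigma/4)\le(1-c')P(4\sigma)$. By iteration, $P(2s/K)\le\Psi(K^{-1})P(s/4)$. Finally, $\cD(z;s/K)\lesssim P(2s/K)+\cD(z';s/K)$ by Bochner's formula, and $P(s/4)$ is bounded by \eqref{e:P}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:cap}}

Suppose that $S$ has positive capacity. Its equilibrium measure $\nu\ne0$ has bounded potential. By the heat kernel lower bound and \eqref{e:upper},
\[
\int_0^1\frac{\nu(B(x,s))}{s^2}\,ds\le C\qquad(x\in S).
\]
So $\nu(B(x,s))/s$ is bounded, and tends to $0$ as $s\to0$ at every $x\in S$.

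Fix a small universal $\tau$, and then a much smaller $\epsilon$. By Egorov's theorem, we may restrict $\nu$ to a compact set $E$ of positive measure on which $\Gamma(\cdot\,;0,t)\le\epsilon$ for some $t>0$. We may assume that $\diam E\ll\sqrt t$ is small. Put
\[
\Xi=\sup\{\nu(B(x,s))/s:\ x\in E,\ s>0\}.
\]
Choose $x_0\in E$ and $R\le2\diam E$ with $\nu(B(x_0,R))\ge\Xi R/2$. For $x\in E\cap B(x_0,R)$, let
\[
s_x=\sup\{s\le100R:\ \nu(B(x,s))\le2\tau\Xi s\}\in(0,2R].
\]

Consider the dyadic radii $s=100R\cdot2^{-k}$. If $s>s_x$, then $B(x,s)\setminus B(x,\tau s)$ has measure at least $\tau\Xi s$. So it contains a point $y\in E$ with
\[
\Gamma_s(x)+\Gamma_s(y)\le\epsilon(x,s):=\Gamma_s(x)+\frac1{\tau\Xi s}\int_{B(x,s)}\Gamma_s\,d\nu .
\]
On $E$ we have $\sum_s\Gamma_s\le\epsilon$. So Fubini's theorem gives $\int_{B(x_0,R)}\sum_s\epsilon(x,s)\,d\nu\lesssim\tau^{-1}\epsilon\,\Xi R$. Hence $\sum_s\epsilon(x,s)\lesssim\epsilon/\tau$ on a set $E'\subset E\cap B(x_0,R)$ with $\nu(E')\ge\Xi R/4$.

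By Vitali's lemma, choose finitely many points $x^i\in E'$, with radii $s_i=s_{x^i}$, such that the balls $B(x^i,s_i/5)$ are disjoint and the balls $B(x^i,s_i)$ cover half of the measure of $E'$. Then
\begin{equation}\label{e:long}
\Xi R/8\le2\tau\,\Xi\sum_is_i .
\end{equation}
We will show that $\sum_is_i\le CR$ with a universal $C$, which contradicts \eqref{e:long} for small $\tau$. Only finitely many points and radii are involved, so we can work on $M_j$ for one large $j$.

Lemma~\ref{l:two}, applied at $x_0$, gives a $\Psi(\epsilon)$-splitting function $z$ on $B(x_0,100R)$. Applied at $x^i$, it gives for each dyadic $s>s_i$ a splitting function $z'$ with $\cD(z';x^i,s)\le C(\tau)\epsilon(x^i,s)$. By Lemmas~\ref{l:notwo} and~\ref{l:decay},
\[
\sum_{s_i/2\le s\le50R}\cD(z;x^i,s)\le\Psi(\epsilon).
\]
Now integrate $\Delta|\nabla z|^2=2|\nabla^2z|^2+2\lambda_j|\nabla z|^2$ against the heat kernel at $x^i$, with a cutoff at scale $R$, over times between $s_i^2$ and $R^2$. This shows that the heat kernel average of $|\nabla z|^2$ stays within $\Psi(\epsilon)$ of $1$. By the Poincar\'e inequality, $z$ is $\Psi(\epsilon)$-splitting on $B(x^i,s)$ for all $s\in[s_i,10R]$, without renormalization.

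For $i\ne k$, put $s=5d(x^i,x^k)\in[s_i+s_k,10R]$. Let $z'$ be the function which Lemma~\ref{l:two} assigns to the pair $x^i,x^k$, with $\frac15$ in place of $\tau$. By Lemma~\ref{l:decay}, $|\nabla(z\pm z')|\le\Psi(\epsilon)$ on $B(x^i,s/4)$ for one choice of sign. So
\[
|z(x^i)-z(x^k)|\ge c\,(s_i+s_k),
\]
with a universal $c>0$. The numbers $z(x^i)$ lie in an interval of length $CR$. Hence $\sum_is_i\le CR$, as required. \qed

\section{Proof of the main theorem}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(2) and (3)]
Assume that $\lambda\le0$. At $\m$-almost every point, small balls are $\delta$-flat for every $\delta$, and their densities converge to a number $\Theta(x)\in(0,\infty)$. Moreover $\m=\Theta\,\cH^3$ on a set of full measure \cite{CC,AHT}.

For a small $\delta'$, let $\theta$ be the supremum of the densities of the $\delta'$-flat balls in $X$. It is finite, by Lemma~\ref{l:density} and part (1). It is also bounded below independently of $\delta'$. So $\theta_j=\theta v_j$ satisfies $\bu_j\le C_1\theta_j$, with $C_1$ independent of $\delta'$. Let $D$ and $\delta$ be given by Proposition~\ref{p:screen}. Then fix $\delta'\ll\delta$, and define $S$ by \eqref{e:S}, using $\delta'$ and $\theta$.

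We claim that for each $x\notin S$ there is $\rho>0$ such that, for large $j$, \eqref{e:star} holds with $\theta_j$ at all $y\in B(x_j,\rho)$. If $\phi(x)<\log\theta$, this follows from the continuity of $\cW_\infty$ and Theorem~\ref{t:mono}. Otherwise, some ball $B(x,\rho)$ is $\delta'$-flat. The corresponding ball in $M_j$ has density $\Theta_j\le(1+o(1))\theta_j$. Lemma~\ref{l:density} gives, with $\Psi=\Psi(\delta')$,
\[
\cW(\cdot,\rho^2)\ge-(1-2\Psi)\log\Theta_j-2\Psi\log\bu_j-\Psi\ge-\log\theta_j-\delta
\]
on $B(x_j,10\rho)$. This proves the claim.

Define $Z$ and $w$ on $M_j$ using $\theta_j$, and put
\[
U_j=\begin{cases}(w-1+D^{-2})^+&\text{where }\dist(\cdot,Z)>D\theta_j,\\0&\text{elsewhere.}\end{cases}
\]
By Proposition~\ref{p:screen}, $U_j$ is Lipschitz over any given compact subset of $X\setminus S$ once $j$ is large. It is uniformly bounded there by \eqref{e:wclose}. Apply Lemma~\ref{l:density} to a $\delta'$-flat ball whose density is close to $\theta$. This shows that $U_j\ge\frac12D^{-2}$ on a set of $\m_j$-measure at least some $m_0>0$, independent of $j$.

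By Proposition~\ref{p:cap}, for each $\epsilon>0$ there is a Lipschitz function $0\le\psi\le1$ on $X$ which vanishes near $S$ and has $\int(|\nabla\psi|^2+1-\psi)\,d\m<\epsilon$. Transplant it to functions $\psi_j$ on $M_j$ with the same properties \cite{CC}. Testing \eqref{e:sub} against $\psi_j^2U_j$ gives
\[
\frac12\int\psi_j^2|\nabla U_j|^2\,d\m_j-2\lambda_j\int\psi_j^2U_j\frac{u_j^2}{\theta_j^2}\,d\m_j\le2\int U_j^2|\nabla\psi_j|^2\,d\m_j\lesssim\epsilon .
\]
For small $\epsilon$, the second integral is bounded below by a multiple of $m_0D^{-2}$. Letting $j\to\infty$ and then $\epsilon\to0$, we find that $\lambda=0$. This proves (2).

The same inequality and the Poincar\'e inequality show that $U_j$ subconverges in measure to a constant, which is at least $\frac12D^{-2}$. So $w$ converges in measure to a constant. By Lemma~\ref{l:density}, $\Theta$ equals a constant $\Theta_0$ almost everywhere, and $u_j/v_j\to\Theta_0$ in measure.

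It remains to identify $\m$ with $\Theta_0\cH^3$ on all of $X$. The functions $F_j=\log\max\{u_j/v_j,\Theta_0/2\}$ are uniformly bounded and converge to a constant in $L^1$. So for fixed $t$,
\[
\int_{\{u_j>\Theta_0v_j/2\}}\big(\langle Q,\nabla^2p\rangle+E\big)=-\int F_j\,\Delta p\longrightarrow0 .
\]
The complement of the domain of integration has $\m_j$-measure $o(1)$. So $\int\langle Q,\nabla^2p\rangle\to0$, by \eqref{e:hess} and Lemma~\ref{l:error}. By \eqref{e:L}, the limit of $L-\log v_j$ is independent of $t$. Theorem~\ref{t:mono} and \eqref{e:rough} now give $\m(B(x,s))\ge cs^3$ for all $x\in X$ and $s\le1$.

So $\m$-null sets are $\cH^3$-null, and $\m=\Theta_0\cH^3$. This also determines $\Theta_0$, so passing to subsequences was harmless. Finally, an $\RCD(0,4)$ space whose measure is $\cH^3$ is $\RCD(0,3)$, by \cite{BG}; see also \cite{BGHZ,Han}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
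We may pass to oriented double covers. Suppose that the volumes tend to zero along a sequence. By the maximal inequality, the splitting map remains $\Psi(\delta)$-splitting at all smaller scales around a definite fraction of the points of the ball. For small $\delta$, the limit therefore has dimension at least three, and hence exactly three. This contradicts Theorem~\ref{t:main}(2). The finiteness of the diffeomorphism types now follows from \cite{CN}.
\end{proof}

\section{Remarks on other collapsing limits}\label{s:remarks}

\subsection{Limits of lower dimension}
We have not proved that negative Einstein four-manifolds never collapse: limits of dimension at most two remain open. Theorem~\ref{t:mono} and Proposition~\ref{p:screen} hold in those cases too. However, $\cW$ then lies far below $-\log u$ at macroscopic scales, so \eqref{e:star} is not available at the relevant level.

\subsection{Flatness and finiteness}
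For hyperk\"ahler K3 surfaces, a three-dimensional limit is a flat orbifold \cite{SZ}. For general Ricci-flat manifolds, Theorem~\ref{t:main} does not give flatness, and it does not bound the Euler characteristic. Its proof uses only $\lambda_j\to0$, and shows that the flux of $w$ through a neighborhood of $S$ tends to zero. A bound on the number of bubbles would seem to require showing that this flux is no larger than that of boundedly many bubbles.

\begin{thebibliography}{BGHZ}

\bibitem[AHT]{AHT} L. Ambrosio, S. Honda and D. Tewodrose, \emph{Short-time behavior of the heat kernel and Weyl's law on $\RCD^*(K,N)$ spaces}, Ann. Global Anal. Geom. \textbf{53} (2018).

\bibitem[BG]{BG} C. Brena and L. Gennaioli, \emph{Improvement of the dimension bound for unweighted RCD spaces}, arXiv:2608.30684.

\bibitem[BGHZ]{BGHZ} C. Brena, N. Gigli, S. Honda and X. Zhu, \emph{Weakly non-collapsed RCD spaces are strongly non-collapsed}, J. Reine Angew. Math. \textbf{794} (2023).

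\bibitem[CC]{CC} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996); \emph{On the structure of spaces with Ricci curvature bounded below I--III}, J. Differential Geom. \textbf{46} (1997) and \textbf{54} (2000).

\bibitem[CFG]{CFG} J. Cheeger, K. Fukaya and M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem[CGT]{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem[CJN]{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. \textbf{193} (2021).

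\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. \textbf{182} (2015).

\bibitem[CT]{CT} J. Cheeger and G. Tian, \emph{Curvature and injectivity radius estimates for Einstein 4-manifolds}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem[CVZ]{CVZ} G. Chen, J. Viaclovsky and R. Zhang, \emph{Collapsing Ricci-flat metrics on elliptic K3 surfaces}, Comm. Anal. Geom. \textbf{28} (2020).

\bibitem[CoN]{CoN} T. H. Colding and A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. \textbf{176} (2012).

\bibitem[DG]{DG} G. De Philippis and N. Gigli, \emph{From volume cone to metric cone in the nonsmooth setting}, Geom. Funct. Anal. \textbf{26} (2016).

\bibitem[Fos]{Fos} L. Foscolo, \emph{ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface}, J. Differential Geom. \textbf{112} (2019).

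\bibitem[Fu]{Fu} K. Fukaya, \emph{Collapsing of Riemannian manifolds and eigenvalues of Laplace operator}, Invent. Math. \textbf{87} (1987).

\bibitem[Gi]{Gi} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.

\bibitem[GW]{GW} M. Gross and P. M. H. Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. \textbf{55} (2000).

\bibitem[Han]{Han} B.-X. Han, \emph{Ricci tensor on $\RCD^*(K,N)$ spaces}, J. Geom. Anal. \textbf{28} (2018).

\bibitem[HSVZ]{HSVZ} H.-J. Hein, S. Sun, J. Viaclovsky and R. Zhang, \emph{Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[KL]{KL} Y. Kitabeppu and S. Lakzian, \emph{Characterization of low dimensional $\RCD^*(K,N)$ spaces}, Anal. Geom. Metr. Spaces \textbf{4} (2016).

\bibitem[LY]{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986).

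\bibitem[Lott]{Lott} J. Lott, \emph{The collapsing geometry of almost Ricci-flat 4-manifolds}, Comment. Math. Helv. \textbf{95} (2020).

\bibitem[Min]{Min} V. Minerbe, \emph{A mass for ALF manifolds}, Comm. Math. Phys. \textbf{289} (2009).

\bibitem[NT]{NT} A. Naber and G. Tian, \emph{Geometric structures of collapsing Riemannian manifolds I, II}, Adv. Lect. Math. \textbf{20} (2011); J. Reine Angew. Math. \textbf{744} (2018).

\bibitem[Ni]{Ni} L. Ni, \emph{The entropy formula for linear heat equation}, J. Geom. Anal. \textbf{14} (2004).

\bibitem[Oz]{Oz} T. Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem[Per]{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Ren]{Ren} T. Ren, \emph{The regular set of Ricci limit spaces}, arXiv:2610.41449.

\bibitem[Rong]{Rong} X. Rong, \emph{A Bochner theorem and applications}, Duke Math. J. \textbf{91} (1998).

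\bibitem[SC]{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, Cambridge University Press, 2002.

\bibitem[SZ]{SZ} S. Sun and R. Zhang, \emph{Collapsing geometry of hyperk\"ahler 4-manifolds and applications}, Acta Math. \textbf{232} (2024).

\end{thebibliography}

\end{document}
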